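\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathrm i}
\newcommand{\de}{\mathrm d}
\newcommand{\eps}{\epsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\ti}[1]{\textit{#1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\newenvironment{claim}{\begin{quote}\itshape}{\end{quote}}

\begin{document}

\title{Spectral coordinates in every rank and at every phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
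\maketitle

\begin{abstract}
Hollands and Neitzke showed that two special kinds of rank $2$ spectral network give coordinate systems on moduli spaces of flat connections. We prove that on a closed surface one obtains coordinates from the WKB spectral network of any spectral curve with simple discriminant, in any rank, at any phase and with either resolution. Such a network may have infinitely many walls and may be dense. We show that nonabelianization converges on a conical region at infinity in the torus of abelian connections, and is a symplectic open embedding there. Its image contains the flat connections attached to a solution of Hitchin's equations, for small spectral parameter in a sector, and their coordinates have the asymptotics predicted by Gaiotto, Moore and Neitzke. Convergence at generic phases, conjectured by Kuwagaki, is proved for punctured surfaces as well.
\end{abstract}

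\tableofcontents

\section{Introduction}

In \cite{HN}, Hollands and Neitzke studied the nonabelianization map of Gaiotto, Moore and Neitzke \cite{GMN} for two classes of rank $2$ spectral networks, associated to ideal triangulations and to pants decompositions. They showed that the map can be inverted, and identified the resulting \ti{spectral coordinates} with those of Fock-Goncharov and Fenchel-Nielsen. They left open the case of more general networks, the case of higher rank, and a direct proof of the WKB asymptotics of the Fenchel-Nielsen coordinates.

The main result of this paper is that, on a closed surface, the existence of spectral coordinates requires no assumption on the rank, the phase or the shape of the WKB network.

\medskip

Let us first recall what has to be done. A spectral curve $\Sigma\subset T^*C$ is a $K$-fold branched cover $\pi:\Sigma\to C$, carrying the tautological $1$-form $\lambda$. Together with a phase $\vt$ it determines a network $\cW_\vt$ of walls on $C$. Given a flat line bundle $\cL$ on $\Sigma$, one modifies the parallel transport of $\pi_*\cL$ by a unipotent factor at each wall. For the networks of \cite{HN} this is a finite procedure. In general a wall may be dense, and for $K>2$ new walls are born where old ones cross. The parallel transport is then only a formal series, and the first problem is to sum it.

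We assume throughout that $\Sigma$ is \ti{simple}: it is connected, its discriminant has only simple zeroes on $C$, and the difference of any two sheets has a pole at each puncture. Following \cite{HN}, we use \ti{almost-flat} line bundles, which have holonomy $-1$ around the ramification points. Fix one of them, $\cL_0$, with all holonomies $\pm1$. Every other one is of the form $\cL_\alpha=\cL_0\otimes(\de+\alpha)$ for a closed $1$-form $\alpha$, so their moduli space $\cM(\Sigma,GL(1))$ is a complex torus. We write $\cX_\gamma$ for the holonomy around a cycle $\gamma$, and $Z_\gamma=\oint_\gamma\lambda$. Fix a norm on $H^1(\Sigma,\C)$, and for $0<\eps<\pi/2$ and $\eta>0$ consider the open set
\begin{equation}\label{eq:domain}
\cU_\vt(\eps,\eta)=\Bigl\{\cL_{\lambda/\zeta+\beta}\ :\ |\arg\zeta-\vt|<\tfrac\pi2-\eps,\quad 0<|\zeta|<\eta,\quad \|\re\beta\|<\tfrac{\eta}{|\zeta|}\Bigr\}.
\end{equation}
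Thus the numbers $\log|\cX_\gamma|$ lie far out in an open cone, and the phases of the $\cX_\gamma$ are unrestricted. We will prove the following three statements.

\begin{claim}
\textbf{\upshape (A) Convergence.} For each $\eps$ there is an $\eta>0$ such that, for all $\vt$ outside a countable set, the nonabelianization series of $\cW_\vt$ converge absolutely and locally uniformly on $\cU_\vt(\eps,\eta)$. Their sums define a flat $GL(K)$-connection $\Psi_\vt(\cL)$ on $C$.
\end{claim}

\begin{claim}
\textbf{\upshape (B) Spectral coordinates.} Suppose $C$ is closed. Then $\eta$ can be chosen so that, for every $\vt$, both limits
\[
\Psi^\pm_\vt=\lim_{\vt'\to\vt\pm0}\Psi_{\vt'}
\]
exist locally uniformly on $\cU_\vt(\eps,\eta)$. Each is a biholomorphism onto an open subset of the moduli space $\cM(C,GL(K))$ of irreducible flat connections, and pulls the Atiyah-Bott form back to the cup product on $H^1(\Sigma,\C)$. For the phases allowed in {\upshape(A)}, both limits equal $\Psi_\vt$.
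\end{claim}

\begin{claim}
\textbf{\upshape (C) Asymptotics.} Suppose $C$ is closed. Let $\nabla(\zeta)=\zeta^{-1}\varphi+D(\zeta)$ be a family of flat connections, where $\varphi$ is an endomorphism-valued $(1,0)$-form with spectral curve $\Sigma$, and $D(\zeta)$ is a family of smooth connections, holomorphic in $\zeta$ near $0$. Fix any $\vt$, $\eps$ and sign. For all small $\zeta$ with $|\arg\zeta-\vt|<\pi/2-\eps$, the connection $\nabla(\zeta)$ is in the image of $\Psi_\vt^\pm$, and its spectral coordinates have asymptotic expansions
\[
\cX_\gamma(\nabla(\zeta))\sim e^{-Z_\gamma/\zeta}\,(c_{\gamma,0}+c_{\gamma,1}\zeta+\cdots),\qquad c_{\gamma,0}\neq0 .
\]
\end{claim}

By (B), the $\log\cX_\gamma$ for a symplectic basis of cycles are Darboux coordinates. When $K=2$ and the network is of Fenchel-Nielsen type, the maps $\Psi^\pm_\vt$ are the nonabelianizations of \cite{HN} for the British and American resolutions. Statement (C) applies in particular to the family $\zeta^{-1}\varphi+D+\zeta\varphi^\dagger$ given by a solution of Hitchin's equations. It is the asymptotic property predicted in \cite{GMNwkb,GMN}, and for Fenchel-Nielsen coordinates in \cite[\S10.1]{HN}.\footnote{For us the parallel transport of $\de+\alpha$ is $\exp(-\int\alpha)$, which accounts for the sign in the exponent. Also, a wall of type $ij$ will carry a map from sheet $j$ to sheet $i$, opposite to the labeling in \cite{HN}.}

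In \S\ref{sec:networks} we construct the networks and show that the number of walls grows at most exponentially with their mass. This gives (A) in \S\ref{sec:nonab}. In \S\ref{sec:max} we prove a maximum principle for the resulting connections. It takes the place of the framings used in \cite{HN}, which are not available when there are neither punctures nor annuli. We deduce (B) for generic phases in \S\ref{sec:moduli}, and for all phases in \S\ref{sec:resolutions}. Finally, (C) is proved in \S\ref{sec:consequences}.

\subsection*{Earlier work}

The networks, their mass filtration and the path lifting rule are due to \cite{GMN}. That paper also argues that nonabelianization is symplectic and conjectures that it gives coordinates; the conjecture was verified for a special class of networks in \cite{snakes}. Ionita and Morrissey \cite{IM} construct nonabelianization for reductive groups, under restrictions on the behavior of the walls. Floer-theoretic constructions for exact spectral curves are given in \cite{Nho,CN,HTY}. Higher rank examples of Fenchel-Nielsen type were worked out in \cite{HK,T3}, and dense networks of rank $3$ are exhibited in \cite{KT}.

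Two earlier results are closest to ours.
\begin{itemize}
\item In any rank, on a punctured surface and for a dense set of phases, Kuwagaki \cite{Kuw} constructs the network and a nonabelianization with coefficients in the Novikov field. In Remark 7.3 of that paper he conjectures that it converges when the Novikov variable is set to $e^{-1/\hbar}$ with $\hbar$ small. For simple curves and all but countably many phases, this is the case $\zeta=\hbar e^{\I\vt}$ of (A). Our construction of the walls follows the same scattering procedure as \cite{GMN,Kuw}; the new ingredient is the estimate of \S\ref{ssec:counting}.
\item For $K=2$ on a closed surface, Fenyes \cite{Fen} constructs abelianization by dynamical methods, as a recipe for the shear-bend coordinates of Thurston and Bonahon \cite{Bon}. So the rank $2$ case of (B) is largely known, in the language of pleated surfaces.
\end{itemize}

Asymptotics of the form (C) are known in rank $2$ for differentials with poles \cite{GMNwkb,IN,All}. In higher rank, the growth of parallel transport along non-critical paths is determined in \cite{KNPS,Moc}. The argument of \S\ref{sec:max} is modeled on the familiar proof of uniqueness of harmonic maps by subharmonicity of the distance.

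\subsection*{What is not proved}

For punctured surfaces we prove only (A). We do not treat curves with non-simple discriminant. We also do not determine the largest domain on which (B) holds, so we do not recover the global form of the results of \cite{HN}. Some restriction of the domain is necessary: already for Fenchel-Nielsen networks the wall coefficients have poles on the torus \cite[\S7]{HN}.

\section{WKB spectral networks}\label{sec:networks}

In this section we construct $\cW_\vt$ for generic $\vt$ and count its walls. It will be important that all estimates are uniform in $\vt$.

\subsection{Spectral curves and trajectories}

Let $C$ be a compact connected Riemann surface with finitely many (perhaps zero) punctures removed. Let $K\ge2$ and
\[
\Sigma=\{\lambda^K+\varphi_1\lambda^{K-1}+\dots+\varphi_K=0\}\subset T^*C,
\]
where $\varphi_k$ is a meromorphic $k$-differential, holomorphic on $C$. Locally we write $\lambda_i$ for the sheets and $\lambda_{ij}=\lambda_i-\lambda_j$. The condition at a puncture $z=0$ is that $|\lambda_{ij}|\ge c\,|\de z/z|$ for some $c>0$ and all $i\ne j$. Let $B\subset C$ be the finite set of branch points. Over each $b\in B$ exactly two sheets meet. We call them $1$ and $2$, and choose a coordinate $x$ at $b$ with $\lambda_{12}^2=4x\,\de x^2$.

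An \ti{$ij$-trajectory} is an oriented curve along which $e^{-\I\vt}\lambda_{ij}$ is real and positive. The integral of this form over an arc of the trajectory is the \ti{mass} of the arc. For a path $a$ on $\Sigma$ we put $Z_a=\int_a\lambda$.

Fix a real-analytic conformal metric on $C$, comparable to $|\de z/z|$ at the punctures. The length of an arc of mass $m$ tends to zero with $m$, uniformly in the arc and in $\vt$. Indeed $|\lambda_{ij}|$ is bounded below, except for $\lambda_{12}$ near a branch point. There a trajectory is a straight line in $y=x^{3/2}$, and $\int|y|^{-1/3}|\de y|=O(m^{2/3})$.

\subsection{A preliminary observation}\label{ssec:finite}

Let $H_{ij}$ denote a local primitive of $e^{-\I\vt}\lambda_{ij}$; near a branch point it is a function of $\sqrt x$. Trajectories lie in level sets of $\im H_{ij}$. We will use the following fact.

\begin{claim}
There are $r>0$ and $N$, independent of $\vt$, such that in any disc of radius $r$ a level set of $\im H_{ij}$ and a level set of $\im H_{kl}$ have at most $N$ transverse intersections. The same holds if one level set is replaced by a geodesic segment of length at most $1$ lying in a fixed compact set.
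\end{claim}

This follows from Gabrielov's theorem \cite[Theorem 3.14]{BM}: the fibers of a compact semianalytic set under a linear projection have a bounded number of connected components. A transverse intersection is an isolated solution of two real-analytic equations, in which $\vt$, the levels and the geodesic are parameters ranging over a compact set. Finitely many charts take care of any compact part of $C$, using $\sqrt x$ at the branch points. Near a puncture we have $\lambda_{ij}=z^{-p/q}f(z^{1/q})\,\de z/z$ with $f$ holomorphic. On the disc $z=z_0e^w$, $|w|\le1$, where $z_0^{1/q}=\sigma e^{\I\psi}$, this becomes
\[
\sigma^p\lambda_{ij}=e^{-\I p\psi-pw/q}f(\sigma e^{\I\psi+w/q})\,\de w .
\]
The right side is analytic in $(w,\sigma,\psi)$ up to $\sigma=0$, and the positive factor $\sigma^p$ does not change the foliation. So these discs also belong to a compact family.

Since $\re H_{ij}$ increases along a trajectory, an arc contained in a disc of radius $r$ passes through any given point at most twice.

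\subsection{Generic phases}

Call two sheets over $z\in C\setminus B$ \ti{linked} if they are equal or their transposition is in the monodromy group of $\pi$. This is an equivalence relation. Let $P_z$ be the set of pairs $ij$ of distinct linked sheets for which some path $a$ from $z^{(j)}$ to $z^{(i)}$ has $Z_a\in e^{\I\vt}\R_{>0}$. Types of the form $ij$ and $jk$ are called \ti{composable}. We say that $\vt$ is \ti{generic} if:
\begin{itemize}
\item[(G1)] No path $a$ which is closed, or has both ends over $B$, has $Z_a\in e^{\I\vt}\R_{>0}$.
\item[(G2)] For each $z$, trajectories of composable types $ij,jk\in P_z$ are transverse at $z$.
\end{itemize}
By (G1), each $P_z$ is a strict partial order on the sheets.

\ti{All but countably many phases are generic.} For (G1) this is clear. For (G2) it is enough to consider one disc in $C\setminus B$ and one pair of continuously varying paths $a,a'$ of types $ij,jk$, with $i,j,k$ distinct and linked. Where (G2) fails, both $f=Z_a/Z_{a'}$ and $g=\lambda_{ij}/\lambda_{jk}$ are real.

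The function $f$ is not a real constant. If it were, then applying the $3$-cycle $(ijk)$ of the monodromy group would give $\lambda_{ij}=f\lambda_{jk}=f^2\lambda_{ki}=f^3\lambda_{ij}$. Then $f=1$, contradicting $\lambda_{ij}+\lambda_{jk}+\lambda_{ki}=0$. So the set where $f$ and $g$ are real is a countable union of points and analytic arcs. Along such an arc we have $\dot f Z_{a'}=(g-f)\dot Z_{a'}$, and $\dot f$ has only isolated zeroes. Hence $\dot Z_{a'}/Z_{a'}$ is real, and $\arg Z_{a'}$ is constant. Each point or arc thus excludes at most one phase.

\subsection{Walls}\label{ssec:walls}

Fix a generic $\vt$. We begin with the rule for creating walls at a point $z\notin B$. For each $ij\in P_z$ let $v_{ij}$ be the direction of the $ij$-trajectory at $z$, and let $x_{ij}$, $y_{ij}$ be matrices supported in the entry $ij$. Place a factor $1-x_{ij}$ on the incoming ray $-v_{ij}$ and a factor $1+y_{ij}$ on the outgoing ray $v_{ij}$. Factors on the same ray commute, by (G2). We require the counterclockwise product of all the factors to be $1$.

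The $ij$ entry of this product is $y_{ij}-x_{ij}$, plus products taken along longer chains from $i$ to $j$ in $P_z$. By induction on the length of the longest such chain, there is a unique solution, of the form
\begin{equation}\label{eq:joint}
y_{ij}=x_{ij}+\sum_{k\ge2}\ \sum_{i=i_0,i_1,\dots,i_k=j}\nu_z(i_0,\dots,i_k)\,x_{i_0i_1}\cdots x_{i_{k-1}i_k}.
\end{equation}
The integers $\nu_z$ depend only on $P_z$ and the cyclic order of the rays, so they are bounded in terms of $K$.

A \ti{wall} $w$ is a maximal forward trajectory with a nonzero integer weight $n_w$. At each of its points $z$, if its type there is $ij$, it carries a path $a$ from $z^{(j)}$ to $z^{(i)}$. This \ti{charge} avoids the ramification points and varies continuously with $z$. The \ti{mass of $w$ at $z$} is $m=e^{-\I\vt}Z_a$. We define the walls of $\cW_\vt$ by induction on their degree.
\begin{itemize}
\item The walls of degree $1$ are the three trajectories leaving each branch point $b$ with type $12$ or $21$. They have weight $-1$. The charge is the lift of the loop which goes back along the wall, circles $b$ counterclockwise, and returns.
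\item Suppose walls $w_1,\dots,w_k$, $k\ge2$, arrive at $z$ with types $i_0i_1,\dots,i_{k-1}i_k$. Then a wall of type $i_0i_k$ is born at $z$, with weight $\nu_z(i_0,\dots,i_k)\prod n_{w_l}$, unless this is zero. Its charge is the concatenation of the charges of its parents, and its degree is the sum of their degrees. The parents continue through $z$.
\end{itemize}
Overlapping walls are counted separately, as are different passages of one wall through $z$. Mass increases along a wall and is additive at a birth. In particular it is positive, and all types occurring at $z$ do belong to $P_z$. By (G1) no wall runs into a branch point. A \ti{joint} is a point where walls of composable types meet. There are countably many walls and joints.

\subsection{Counting walls}\label{ssec:counting}

Decrease $r$ so that the discs $D_b$ of radius $r$ around the branch points have disjoint closures, contained in the domains of the coordinates $x$. Fix $m_0>0$ so that every arc of mass $m_0$ has length less than $r/3$. Cut each wall into consecutive arcs of mass $m_0$. We call the first arc of a wall of degree $1$ a \ti{stub}, and every other arc a \ti{piece}. For a piece $p$, let $n_p$ be the weight of its wall, and $m_p$ the mass of that wall at the beginning of $p$. Stubs meet one another only at branch points. So a birth involves at most one stub, and $m_p\ge m_0$ for all $p$. In the rest of this section we show:

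\begin{claim}
There are constants $s_0$ and $N$ such that, for all generic $\vt$ and all $s\ge s_0$,
\begin{equation}\label{eq:count}
\sum_{p}|n_p|\,e^{-sm_p}\le Ne^{-sm_0}.
\end{equation}
\end{claim}

Here and below, $N$ may change from line to line. Let $Q_d$ be the part of the sum coming from walls of degree at most $d$, so that $Q_0=0$. By \S\ref{ssec:finite} and (G2), a given list of parent arcs produces at most $N$ walls. Each of these contributes a geometric series, so $Q_d$ is finite by induction. We divide the pieces occurring in $Q_d$ into three classes.
\begin{enumerate}
\item Pieces which are not the first arc of their wall. Comparing each with the preceding arc, we see that they contribute at most $e^{-sm_0}(3|B|+Q_d)$.
\item First arcs of walls which have at least two pieces among their parents. They contribute at most $N(Q_{d-1}^2+\dots+Q_{d-1}^K)$.
\item First arcs of walls whose parents are one stub and one piece.
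\end{enumerate}
The third class is the delicate one, since a stub may add arbitrarily little mass. Given a piece in this class, trace its ancestry back to a piece of class 1 or 2. We obtain a sequence $p_0,p_1,\dots,p_l$, in which $p_k$ is born at a point $z_k$ where $p_{k-1}$ crosses a stub. We claim that $l$ is bounded.

Each $p_k$ meets a stub, so the whole sequence lies in a single disc $D_b$. Normalize all the $H_{ij}$ to vanish at $b$. At a point of an arc of type $ij$, let $H$ be the value of $H_{ij}$. Then $H-m$ is constant along each arc, is additive at a birth, and vanishes on stubs. So it takes one value $h$ on all of $p_0,\dots,p_l$. Each $z_k$ is therefore a transverse intersection of a stub with one of the finitely many level sets $\im H_{ij}=\im h$. Moreover the values of $H=m+h$ on $p_{k-1}$ at $z_k$ are distinct for different $k$, since the mass increases strictly. By \S\ref{ssec:finite}, $l$ is bounded independently of $\vt$.

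A piece has a bounded number of children of class 3, and the term of each child in \eqref{eq:count} is at most $\max|\nu_z|$ times that of the parent. Since $l$ is bounded, class 3 contributes at most a constant times the contribution of classes 1 and 2. Altogether,
\[
Q_d\le N_0\bigl(e^{-sm_0}(1+Q_d)+Q_{d-1}^2+\dots+Q_{d-1}^K\bigr),
\]
with $N_0$ independent of $d$, $s$ and $\vt$. If $N_0e^{-sm_0}\le\frac12$ and $Q_{d-1}\le1$, this gives $Q_d\le2N_0e^{-sm_0}+2N_0KQ_{d-1}^2$. For all sufficiently large $s$ it follows by induction that $Q_d\le4N_0e^{-sm_0}$ for every $d$. This proves \eqref{eq:count}.

\section{Constructing nonabelianizations}\label{sec:nonab}

In this section we prove (A).

\subsection{Convergence}\label{ssec:convergence}

Represent $H^1(\Sigma,\R)$ by a vector space of closed $1$-forms which vanish over the discs $D_b$ and are bounded for the metric pulled back from $C$. Let $\cH$ be its complexification. In \eqref{eq:domain} we always take $\beta\in\cH$, and write
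\[
\alpha=\lambda/\zeta+\beta,\qquad R=1/|\zeta| .
\]
The bundle $\cL=\cL_\alpha$ has the same fibers as $\cL_0$, and these have a natural norm. Parallel transport along a path $a$ is $\cX_a=\pm\exp(-\int_a\alpha)$. To a point of a wall $w$ of type $ij$ and charge $a$ we attach
\[
e_w=n_w\cX_a:\ \cL_j\to\cL_i .
\]

If $v$ is a positive tangent vector to an $ij$-trajectory, then $\re(\lambda_{ij}(v)/\zeta)\ge R\sin\eps\,|\lambda_{ij}(v)|$. Also $|\re(\beta_i-\beta_j)(v)|\le N\eta R\,|\lambda_{ij}(v)|$, because $|\lambda_{ij}|$ is bounded below outside the discs $D_b$. So if $\eta$ is small, induction on the degree gives
\begin{equation}\label{eq:decay}
|e_w|\le|n_w|\,e^{-sm},\qquad s=\tfrac12R\sin\eps\ge s_0+1 .
\end{equation}

Call a broken geodesic $\wp$ \ti{regular} if it avoids branch points and joints, has its ends and corners off the walls, and is transverse to every wall. By Sard's theorem, almost every segment starting from a point off the walls is regular. For regular $\wp$ we define $F(\wp)$ from the parallel transport of $\pi_*\cL$, by inserting $1+e_w$ when $\wp$ crosses $w$ from right to left, and $1-e_w$ when it crosses the other way. Factors inserted at the same point commute. The product is to be expanded as a sum over finite sets of crossings.

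By \S\ref{ssec:finite}, $\wp$ crosses each piece or stub a bounded number of times. By \eqref{eq:count} and \eqref{eq:decay}, the sum of $|e_w|$ over all crossings with pieces is $O(e^{-sm_0})$. So the series $F(\wp)$ converges absolutely and locally uniformly on $\cU_\vt(\eps,\eta)$. The same estimates show that omitting the crossings at mass greater than $M$ changes $F(\wp)$ by $O(e^{-M})$, uniformly in $\vt$.

\subsection{Flatness}

It remains to see that $F(\wp)=1$ when $\wp$ is the boundary of a small regular triangle. By absolute convergence, it is enough to prove this as an identity of formal series in the $\cX_a$. Define the \ti{order} of $\cX_a$ to be $\re(e^{-\I\vt}Z_a)$. Keep only the part of the network with mass at most $M$. By \eqref{eq:count} this is a finite union of compact arcs, and so it defines a flat connection on the complement of the branch points, the ends of the arcs, and finitely many joints.

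At a branch point there is no monodromy. To see this, follow a frame counterclockwise around $b$. The monodromy $\tau$ of $\pi_*\cL$ on sheets $1,2$ is antidiagonal with $\tau^2=-1$, so we can take $\tau=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The three stubs have types $12$, $21$, $12$, and contribute
\[
\begin{pmatrix}1&-1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\1&1\end{pmatrix}\begin{pmatrix}1&-1\\0&1\end{pmatrix}=\tau^{-1}.
\]
At any other point, apply \eqref{eq:joint} with $x_{ij}$ the sum of the incoming $e_w$ of type $ij$. It shows that the monodromy is $1$ up to terms of order at least $M$.

Transport along a segment in the triangle has only terms of order at least $-N$, with $N$ independent of $M$. The monodromy around the triangle is a product of conjugates of the local monodromies by such transports, so for large $M$ it is $1$ up to terms of order at least $M-N$. The walls we discarded also affect only terms of order at least $M-N$. Letting $M\to\infty$ gives $F(\wp)=1$.

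Thus $F$ is the parallel transport of a flat connection $\Psi_\vt(\cL)$, whose fiber at a point off the walls is that of $\pi_*\cL$. This proves (A).

\section{A maximum principle}\label{sec:max}

From now on $C$ is closed, except in \S\ref{ssec:defects}. Since $\Sigma$ is simple, $C$ has genus $g\ge2$, and we use the hyperbolic metric. We fix $\eps$, and $N$ denotes constants depending only on $\Sigma$ and $\eps$.

\subsection{Admissible sequences}\label{ssec:admissible}

We will prove statements about small $\eta$ by considering a sequence of possible counterexamples. An \ti{admissible sequence} is a sequence $(\vt_n,\zeta_n,\beta_n)$ with $\vt_n$ generic and
\[
|\arg\zeta_n-\vt_n|<\tfrac\pi2-\eps,\qquad R_n\to\infty,\qquad \re\beta_n=o(R_n).
\]
We suppress the index $n$, pass to subsequences when convenient, and write $E=\Psi_\vt(\cL_\alpha)$. A quantity is \ti{exponentially small} if it is $O(e^{-cR})$ for some $c>0$. Norms of sections are evaluated only on the set $C^\circ$ of points which lie on no wall of any network in the sequence. This set has full measure.

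Let $F^0(\wp)$ be the transport computed using only the stubs. If $\wp$ is regular, has length $\ell\le1$ and consists of at most two segments, then \S\ref{ssec:convergence} gives
\begin{equation}\label{eq:basic}
|F(\wp)|\le Ne^{NR\ell},\qquad |F(\wp)-F^0(\wp)|\le Ne^{NR\ell-c_0R},\qquad c_0=\tfrac12m_0\sin\eps .
\end{equation}
Any two nearby points of $C^\circ$ are joined by such a path, of length at most twice their distance.

Near a fixed point of $C\setminus B$ the mass of the stubs is bounded below, so their factors are exponentially close to $1$. It follows from \eqref{eq:basic} that \ti{each point of $C\setminus B$ has a neighborhood, independent of $n$, on which there is a flat isomorphism $E\simeq\pi_*\cL$ exponentially close to the identity.}

\subsection{Nearly flat sections}\label{ssec:max}

Let $V$ be a sequence of flat bundles on $C$ of fixed rank, with norms over $C^\circ$, such that:
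\begin{enumerate}
\item[(i)] Transport between points at a small distance $\ell$ has norm at most $Ne^{NR\ell}$.
\item[(ii)] Each point of $C\setminus B$ has a neighborhood with a flat frame $(s_k)$, for which $|\sum a_ks_k|$ is uniformly comparable to $\max|a_ks_k|$, and each $R^{-1}\log|s_k|$ converges uniformly to a harmonic function.
\end{enumerate}
Call a sequence of sections $\xi$ over $C^\circ$ \ti{nearly flat} if $\sup|\xi|=1$, and every point of $C$ has a fixed neighborhood on which $\xi$ is exponentially close to a flat section. We do not require $\xi$ to be continuous. Cover $C\setminus B$ by countably many small discs, on each of which $\xi=\sum a_ks_k+O(e^{-cR})$. Since $C$ is compact we can use one $c$ for all the discs. Along a subsequence all the limits
\[
h_k=\lim R^{-1}\log|a_ks_k|
\]
exist. Each is harmonic and nonpositive, or identically $-\infty$.

\begin{claim}
On each disc, every $h_k$ is either identically zero or everywhere negative, and at least one $h_k$ is identically zero.
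\end{claim}

The first assertion is the maximum principle for harmonic functions. For the second, note that
\[
f=\lim R^{-1}\log\max(|\xi|,e^{-cR})=\max(-c,\max_kh_k).
\]
The first expression shows that $f$ does not depend on the disc. The second shows that it extends to a bounded continuous subharmonic function on $C\setminus B$. Such a function extends subharmonically across the finite set $B$, and so is constant. Now take points where $|\xi|\ge\frac12$, converging along a subsequence to some $z_*\in C$. By (i) and near flatness at $z_*$, we have $f\ge-N\ell$ at a small distance $\ell$ from $z_*$. So the constant is zero, which proves the claim.

\subsection{Three applications}\label{ssec:applications}

\begin{claim}
{\upshape(a)} For an admissible sequence, $E$ is irreducible for all large $n$.

{\upshape(b)} If two admissible sequences with the same phases $\vt_n$ have $E_1\simeq E_2$, then along a subsequence $\cL_{\alpha_2}\simeq\cL_{\alpha_1+u}$, with $u\in\cH$ exponentially small.

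{\upshape(c)} There is no nearly flat sequence of traceless sections of $\End E$.
\end{claim}

For (a), we first observe that the monodromy group of $\pi$ contains every transposition. Indeed, on the Galois closure of $\pi$, $\lambda_{ij}$ is a section of the pullback of the canonical bundle of $C$. This has positive degree, so $\lambda_{ij}$ has a zero, and the local monodromy there is $(ij)$.

Now suppose that along a subsequence $E$ has a flat subbundle $E'$ of rank $k$, with $0<k<K$. By Hodge theory, $\det E'$ has a metric for which its flat sections satisfy $\de\log|s|=-R\re\mu_n$, with $\mu_n$ a holomorphic $1$-form on $C$. The $\mu_n$ are bounded, by \eqref{eq:basic}, so we may assume $\mu_n\to\mu$. Apply \S\ref{ssec:max} to the normalized inclusion, which is a flat section of $\Hom(\det E',\wedge^kE)$. We find that $\sum_{i\in I}\lambda_i=\mu$ on a disc, for some set $I$ of $k$ sheets. Exchanging a sheet $i\in I$ with a sheet $j\notin I$ by monodromy gives $\lambda_i=\lambda_j$, a contradiction.

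For (b), put $R=\max(R_1,R_2)$, and assume $1/(R\zeta_1)\to t_1$ and $1/(R\zeta_2)\to t_2$. Apply \S\ref{ssec:max} to a normalized isomorphism $\xi\in\Hom(E_1,E_2)$, using the frames of matrix units given by \S\ref{ssec:admissible}. Whenever $h_{ij}$ is finite,
\begin{equation}\label{eq:dh}
\de h_{ij}=-\re(t_2\lambda_i-t_1\lambda_j).
\end{equation}
So $t_2\lambda_i=t_1\lambda_j$ on a disc, for some $i,j$. Since $\Sigma$ is irreducible, $t_1$ and $t_2$ are both nonzero, and multiplication by $t=t_2/t_1$ preserves $\Sigma$. As $\varphi_K\neq0$, the number $t$ is a root of unity, of order $q$ say, and the equation of $\Sigma$ is a polynomial in $\lambda^q$. At a zero of $\varphi_K$ at least $q$ sheets meet, so $q\le2$. The arguments of $\zeta_1$ and $\zeta_2$ differ by less than $\pi-2\eps$, which excludes $t=-1$. Hence $t_1=t_2$.

By \eqref{eq:dh}, $h_{ij}$ is now negative for $i\neq j$, so on each disc some $h_{ii}$ is zero. The diagonal entries of $\xi$ form a function $\xi^{\rm ab}$ on $\pi^{-1}(C^\circ)$. Locally on $\Sigma\setminus\pi^{-1}(B)$ it is exponentially close to a flat section of $\de+\alpha_2-\alpha_1$. Transport for this connection along a fixed path has size $e^{o(R)}$. Start at a point where $|\xi^{\rm ab}|=e^{o(R)}$, and go around any fixed loop in $\Sigma\setminus\pi^{-1}(B)$. We find that the holonomy of $\de+\alpha_2-\alpha_1$ is exponentially close to $1$. These loops generate $H_1(\Sigma,\Z)$, so (b) follows.

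The last paragraph applies equally to a nearly flat section of $\End E$, with $\alpha_1=\alpha_2$. Since $\Sigma\setminus\pi^{-1}(B)$ is connected, it shows that at a fixed point of $C^\circ$ all diagonal entries are exponentially close to one number, of size $e^{o(R)}$. So the trace is nonzero, which proves (c).

\section{Moduli spaces and spectral coordinates}\label{sec:moduli}

In this section we prove (B) for generic phases, with $\eta$ independent of the phase. We also give a criterion for a connection to have an abelianization.

\subsection{The integrated version}

Given an admissible sequence, choose a geodesic triangulation of $C$ with small mesh $\rho$, whose edges are regular for every network in the sequence. For an oriented edge $e$ from $v$ to $v'$, and $u\in\cH$ with $\|u\|\le1$, let $F_e(u)$ be the transport of $\Psi_\vt(\cL_{\alpha+u})$ along $e$. Put $F_e=F_e(0)$.

We write $X\lesssim Y$ if $X\le e^{N\rho R}\,Y$ for all large $n$, \ti{where $N$ does not depend on the triangulation}. Constants which depend on the triangulation but not on $n$ are absorbed by this notation. Its purpose is that a bounded number of such losses can be compensated by any given gain $e^{-cR}$, if $\rho$ is chosen small enough. By \eqref{eq:basic} we have $|F_e(u)^{\pm1}|\lesssim1$. By Cauchy's estimates the same holds for the first two derivatives in $u$, when $\|u\|\le\frac12$.

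Let $A^0\xrightarrow{d}A^1\xrightarrow{d}A^2$ be the simplicial cochain complex of $\End E$. The value of a cochain on a simplex is taken in the fiber at its first vertex, which gives each $A^k$ a Hermitian norm. Let $A^1_{\rm cl}$ be the space of cocycles. The differential of $\Psi_\vt$ sends $u$ to the class of the cocycle
\[
\dot F(u)_e=F_e^{-1}\,\tfrac{\de}{\de t}\big|_{t=0}F_e(tu).
\]
The Atiyah-Bott form $\omega$ is the cup product on $H^1(C,\End E)$ combined with the trace. In particular $|\omega(y,y')|\lesssim\|y\|\|y'\|$ for cocycles $y,y'$.

\subsection{The symplectic form}\label{ssec:symplectic}

\begin{claim}
For generic $\vt$ and $u,u'\in\cH$, on the domains given by {\upshape(A)} we have
\begin{equation}\label{eq:symplectic}
\omega(\dot F(u),\dot F(u'))=\int_\Sigma u\wedge u' .
\end{equation}
\end{claim}

Fix $\vt$, $u$, $u'$, and let $f$ be the difference of the two sides. It is independent of the triangulation, and is holomorphic on the union over $\eps$ of the domains in (A). This union is connected and invariant under the compact torus. So $f$ has a single Laurent expansion
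\[
f=\sum_{\gamma\in H_1(\Sigma,\Z)}f_\gamma\,x_\gamma,\qquad x_\gamma=\exp\Bigl(-\oint_\gamma\alpha\Bigr).
\]

We claim that $f\to0$ along every admissible sequence with phase $\vt$. By \eqref{eq:basic} and Cauchy's estimates, if $\rho$ is small we may replace $F$ by $F^0$ in the simplicial formula for the cup product, with exponentially small error. Each triangle either lies in a disc $D_b$ or misses the stubs. In the first case $F^0$ does not depend on $u$, since $u$ vanishes over $D_b$. In the second case $F^0$ is abelian, and $\dot F^0(u)_e$ is diagonal, with entries the integrals of $-u$ over the lifts of $e$. So the formula becomes the simplicial cup product of $u$ and $u'$ on $\Sigma$, which proves the claim.

Let $\zeta\to0$ along a ray $\arg\zeta=\phi$ with $|\phi-\vt|<\pi/2$, and average $f/x_\gamma$ over imaginary $\beta$. The claim gives $|f_\gamma|\exp(-R\re(e^{-\I\phi}Z_\gamma))\to0$. If $f_\gamma\ne0$, then $\re(e^{-\I\phi}Z_\gamma)>0$ for all these $\phi$, that is, $Z_\gamma\in e^{\I\vt}\R_{>0}$. This is forbidden by (G1). Hence $f=0$.

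\subsection{Linear estimates}\label{ssec:linear}

\begin{claim}
For $\xi\in A^0$ with traceless part $\xi_0$, for $y\in A^1$ and for $u\in\cH$,
\begin{equation}\label{eq:linear}
\|\xi_0\|+\|u\|\lesssim\|d\xi+\dot F(u)\|,\qquad \operatorname{dist}(y,A^1_{\rm cl})\lesssim\|dy\| .
\end{equation}
For large $n$, every cocycle is of the form $d\xi+\dot F(u)$.
\end{claim}

We first show $\|\xi_0\|\lesssim\|d\xi_0\|$. Extend the value of $\xi_0$ at each vertex to a flat section on the disc of radius $3\rho$ around it. At each point of $C^\circ$, take the section belonging to a nearest vertex. This gives a traceless section with supremum at least a constant times $\|\xi_0\|$. Near any point it differs from one flat section by an amount $\lesssim\|d\xi_0\|$. If $\|d\xi_0\|\le e^{-N'\rho R}\|\xi_0\|$ along a subsequence, with $N'$ large enough and $\xi_0\ne0$, the normalized section would be nearly flat. This contradicts \S\ref{ssec:applications}(c).

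Next we use the trace to identify $\End E$ with its dual. The transpose of $d:A^1\to A^2$ then takes a flat section on each triangle to its jumps across the edges. The argument just given bounds this transpose from below on traceless cochains. So on traceless cochains $d:A^1\to A^2$ has a right inverse of norm $\lesssim1$. The scalar part of the complex does not depend on $n$. This gives the second estimate.

Given $u$, choose $u'$ of norm $1$ with $\|u\|\le N|\int u\wedge u'|$. By \eqref{eq:symplectic},
\[
\|u\|\le N\,|\omega(d\xi+\dot F(u),\dot F(u'))|\lesssim\|d\xi+\dot F(u)\| .
\]
Therefore also $\|\xi_0\|\lesssim\|d\xi\|\lesssim\|d\xi+\dot F(u)\|$, which is the first estimate.

Finally, we have seen that $H^0(C,\End E)$ and $H^2(C,\End E)$ are one-dimensional. So $H^1(C,\End E)$ has dimension $2+K^2(2g-2)$. Since $|B|=K(K-1)(2g-2)$, this equals $\dim\cH$ by Riemann-Hurwitz. The map $u\mapsto[\dot F(u)]$ is injective, hence surjective.

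From now on let $A^0_*\subset A^0$ be the subspace on which the sum of the traces over all vertices is zero. It is a complement to the constant scalars. Since the scalar part of the complex is fixed, for $\xi\in A^0_*$ the first estimate of \eqref{eq:linear} holds with $\|\xi\|$ in place of $\|\xi_0\|$.

\subsection{Injectivity}\label{ssec:injective}

\begin{claim}
There is an $\eta>0$ such that, for every generic $\vt$, the map $\Psi_\vt$ is a symplectic open embedding of $\cU_\vt(\eps,\eta)$ in $\cM(C,GL(K))$.
\end{claim}

By \S\ref{ssec:applications}(a), the values of $\Psi_\vt$ are irreducible if $\eta$ is small. By \eqref{eq:symplectic} and the equality of dimensions, $\Psi_\vt$ is then a local biholomorphism.

Suppose that no $\eta$ makes all the $\Psi_\vt$ injective. By \S\ref{ssec:applications}(b), there is an admissible sequence with $\Psi_\vt(\cL_{\alpha+u})\simeq\Psi_\vt(\cL_\alpha)$ and $0<\|u\|\le e^{-cR}$. Choose $\rho$ small compared to $c$. The isomorphism is given by $G\in A^0$ with $\|G\|=1$ and
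\begin{equation}\label{eq:intertwine}
G_{v'}F_e(u)=F_eG_v .
\end{equation}
So $\|dG\|\lesssim\|u\|$, and by \S\ref{ssec:linear} the component of $G$ in $A^0_*$ has norm $\lesssim\|u\|$. After rescaling we can write $G=1+\xi$ with $\|\xi\|\lesssim\|u\|$. Expanding \eqref{eq:intertwine} to first order and using \eqref{eq:linear}, we get
\[
\|u\|\lesssim\|d\xi+\dot F(u)\|\lesssim\|u\|^2 .
\]
For small $\rho$ this contradicts $0<\|u\|\le e^{-cR}$.

\subsection{Constructing abelianizations}\label{ssec:criterion}

\begin{claim}
Suppose given an admissible sequence, a sequence of flat connections $E'$ on $C$, and $c>0$. Suppose that for arbitrarily fine triangulations the fibers of $E'$ and $E$ at the vertices can be identified, in such a way that the edge transports satisfy $|F'_e-F_e|\lesssim e^{-cR}$. Then $E'\simeq\Psi_\vt(\cL_{\alpha+u})$ for all large $n$, with $u\in\cH$ exponentially small.
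\end{claim}

Take $\rho$ small compared to $c$. Put $y_e=F_e^{-1}F'_e-1$, so that $\|y\|\lesssim e^{-cR}$. On a fixed ball in $A^0_*\oplus\cH$ define
\[
\Phi(\xi,u)_e=F_e^{-1}e^{\xi_{v'}}F_e(u)e^{-\xi_v}-1 .
\]
We want to solve $\Phi(\xi,u)=y$. Let $\Pi$ be the orthogonal projection of $A^1$ onto $A^1_{\rm cl}$. The derivative of $\Pi\Phi$ at $0$ is $(\xi,u)\mapsto d\xi+\dot F(u)$, which by \S\ref{ssec:linear} has an inverse of norm $\lesssim1$. The second derivatives of $\Phi$ are also $\lesssim1$. The inverse function theorem therefore gives $(\xi,u)$, of norm $\lesssim e^{-cR}$, such that $y'=\Phi(\xi,u)$ satisfies $\Pi y'=\Pi y$.

Now consider the map which sends a small cochain $z\in A^1$ to the holonomies of the edge transports $F_e(1+z_e)$ around the triangles. Its derivative at $0$ is $d$, and its second derivatives are $\lesssim1$. It takes the value $1$ at both $y$ and $y'$, since both come from flat connections. As $y-y'$ is orthogonal to $A^1_{\rm cl}$, \eqref{eq:linear} gives
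\[
\|y-y'\|\lesssim\|d(y-y')\|\lesssim e^{-cR}\|y-y'\| .
\]
So $y=y'$ for large $n$, as desired.

\section{Resolutions}\label{sec:resolutions}

To reach the non-generic phases, we first compare two generic ones.

\subsection{Changing the phase}\label{ssec:wallcrossing}

Let $\vt,\vt'$ be generic with $|\vt-\vt'|<\pi$. Define $\cU_{\vt\vt'}(\eps,\eta)$ as in \eqref{eq:domain}, imposing the condition on $\arg\zeta$ for both phases.

\begin{claim}
There are $\eta,c>0$, depending only on $\Sigma$ and $\eps$, such that $\cK_{\vt\vt'}=\Psi_\vt^{-1}\circ\Psi_{\vt'}$ is defined on $\cU_{\vt\vt'}(\eps,\eta)$, and
\begin{equation}\label{eq:K}
\cK_{\vt\vt'}(\cL_\alpha)=\cL_{\alpha+u},\qquad\|u\|\le e^{-cR}.
\end{equation}
The Laurent expansion $u=\sum u_\gamma x_\gamma$ involves only those $\gamma$ for which $Z_\gamma\ne0$ and $\arg Z_\gamma$ lies between $\vt$ and $\vt'$.
\end{claim}

For \eqref{eq:K} it is enough to verify the hypothesis of \S\ref{ssec:criterion}, with $E'=\Psi_{\vt'}(\cL_\alpha)$, along any sequence which is admissible for both phases. In the coordinate $x$, the stubs at $b$ are radii of the disc $|\int_b\lambda_{12}|\le m_0$. As the phase moves from $\vt$ to $\vt'$ they turn through an angle less than $2\pi/3$, sweeping out three disjoint sectors. Continue $e_w$ flatly over the sector swept by $w$. If $w$ has type $ij$, then on this sector
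\[
|e_w|\le\exp\Bigl(-R\sin\eps\,\Bigl|\int_b\lambda_{ij}\Bigr|\Bigr).
\]
Let $G=1\pm e_w$ on the sectors, with the sign which moves each stub from its new position back to its old one, and let $G=1$ elsewhere. Then $G^{\pm1}$ is bounded. After the gauge transformation $G$, the transport $F^0$ for $\vt'$ differs from that for $\vt$ only by factors $1\pm e_w$ on the circular boundaries of the sectors. There $|e_w|\le e^{-2c_0R}$. Together with \eqref{eq:basic}, this is the required hypothesis.

For small $\eta$ the solution $u$ is unique and holomorphic, by \S\ref{ssec:injective}. Apply Cauchy's estimate to its Laurent coefficients, and optimize over $\re\beta$. With $\|\gamma\|$ the dual norm, we find
\begin{equation}\label{eq:coefficients}
\|u_\gamma\|\le\exp\bigl(R\,(\re(e^{-\I\phi}Z_\gamma)-\eta\|\gamma\|-c)\bigr)
\end{equation}
for all $R>1/\eta$ and all allowed $\phi=\arg\zeta$. Letting $R\to\infty$, we see that $u_\gamma\neq0$ forces $\re(e^{-\I\phi}Z_\gamma)\ge c+\eta\|\gamma\|$. The coefficients $u_\gamma$ do not depend on $\eps$. So $\re(e^{-\I\phi}Z_\gamma)>0$ for all $\phi$ at distance less than $\pi/2$ from both phases, which is the last assertion.

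\subsection{The one-sided limits}

Now let $\vt_0$ be arbitrary. Choose $\eta$ so that \S\ref{ssec:injective} and \S\ref{ssec:wallcrossing} hold with parameters $(\eps/2,2\eta)$, and consider only generic phases within $\eps/2$ of $\vt_0$. All the maps $\cK_{\vt\vt'}$ are then defined on $\cU_{\vt_0}(\eps,2\eta)$, and send $\cU_{\vt_0}(\eps,\eta)$ into this set. The corresponding functions $u$ are uniformly bounded, so they are locally equicontinuous.

Let $\vt$ and $\vt'$ tend to $\vt_0$ from the same side. Each fixed $Z_\gamma\ne0$ eventually lies outside the sector between them. So each coefficient $u_\gamma$ eventually vanishes, and by Montel's theorem $\cK_{\vt\vt'}$ tends to the identity locally uniformly.

Fix one generic phase $\vt_*$. Since $\cK_{\vt_*\vt'}=\cK_{\vt_*\vt}\circ\cK_{\vt\vt'}$, equicontinuity shows that $\cK_{\vt_*\vt}$ is locally uniformly Cauchy on $\cU_{\vt_0}(\eps,\eta)$ as $\vt\to\vt_0\pm0$. Its limit $\cK^\pm$ still satisfies \eqref{eq:K}. It is symplectic, hence locally biholomorphic. A locally biholomorphic limit of injective holomorphic maps is injective. Therefore
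\[
\Psi^\pm_{\vt_0}=\Psi_{\vt_*}\circ\cK^\pm
\]
exists and is a symplectic open embedding. If $\vt_0$ is generic, then by (G1) the same argument works with $\vt'=\vt_0$, and gives $\Psi^\pm_{\vt_0}=\Psi_{\vt_0}$. This completes the proof of (B).

\subsection{Fenchel-Nielsen networks}

All wall factors have determinant $1$, so $\det\Psi^\pm_\vt(\cL)=\det\pi_*\cL$. When $\varphi_1=0$, we therefore get coordinates on moduli of flat $SL(K)$-connections by restricting to those $\cL$ for which $\det\pi_*\cL$ is trivial. For $K=2$ these are the equivariant connections of \cite{HN}.

Suppose $K=2$, and the critical graph at phase $\vt$ is a Fenchel-Nielsen network. There are no joints. At phase $\vt+\delta$ each wall follows the boundary of an annulus, at flat distance $m|\sin\delta|$ when its mass is $m$. Up to any fixed mass, the walls running in one direction along a saddle connection thus lie on one side of it, and those running in the other direction lie on the other side. The factors on one side combine into a single unipotent matrix. By the estimate at the end of \S\ref{ssec:convergence}, we can pass to the limit $\delta\to0^\pm$. The result is a flat connection with two unipotent jumps at each double wall. By the uniqueness proved in \cite[\S7]{HN}, it is the nonabelianization constructed there, and the two signs give the two resolutions.

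The interpretation by lengths and twists carries over to any rank. Suppose that a simple closed curve $\wp\subset C\setminus B$ lifts to $K$ closed curves $\gamma_i$. Suppose also that, for each $M$, it misses all walls up to mass $M$ when the phase is close enough to $\vt$ on the chosen side. By the same estimate, the eigenvalues of the monodromy of $\Psi_\vt^\pm(\cL)$ around $\wp$ are exactly the $\cX_{\gamma_i}$. Where these are distinct, the Hamiltonian flows of the $\log\cX_{\gamma_i}$ are the twist flows along $\wp$ \cite{Gol}. By (B) they act as $\cX_\gamma\mapsto t^{\langle\gamma_i,\gamma\rangle}\cX_\gamma$, which is the property used in \cite{HN} to characterize twist coordinates. We do not address which curves $\Sigma$ admit a whole pants decomposition of this kind when $K>2$.

\section{Some consequences}\label{sec:consequences}

\subsection{Asymptotics}

We now prove (C), at first for generic $\vt$. On a small disc, choose a frame which is holomorphic for the $(0,1)$ part of $D(\zeta)$ and depends holomorphically on $\zeta$. By flatness, in this frame $\nabla(\zeta)=\de+\zeta^{-1}A(z,\zeta)\,\de z$ with $A$ holomorphic and $A(z,0)\,\de z=\varphi$.

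We use the classical theorems of Sibuya and Wasow on block diagonalization and on simple turning points \cite[\S\S26, 29, 30]{Was}, \cite{Sib}. They give the following. For each point of $C$ and each direction of $\zeta$, there are a disc around the point, a sector around the direction, and a holomorphic gauge transformation on their product. It has a uniform asymptotic expansion in powers of $\zeta$, with invertible leading term. If the point is not in $B$, it takes $\nabla(\zeta)$ to $\bigoplus_i(\de+\lambda_i/\zeta)$. At a branch point the same holds with the first two summands replaced by
\begin{equation}\label{eq:airy}
\de+\frac1\zeta\left(\frac{\lambda_1+\lambda_2}2+\begin{pmatrix}0&1\\x&0\end{pmatrix}\de x\right).
\end{equation}

Fix a direction $\phi$ with $|\phi-\vt|<\pi/2$, and let $\zeta\to0$ in a narrow sector around it. Cover $C$ by finitely many small convex discs $U_p$ of this kind, with each branch point in the closure of only one. The argument has three steps.

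\medskip

\ti{Local models.} We claim that on $U_p$ there is a flat isomorphism $\iota_p$ from $\nabla(\zeta)$ to a model connection. The model is $\pi_*\cL_{\lambda/\zeta}$, reglued along the three stubs if $U_p$ contains a branch point. Moreover $\iota_p$ has an asymptotic expansion with invertible leading term, uniformly on compact subsets of $U_p\setminus B$.

Only the block \eqref{eq:airy} needs comment. Up to a scalar exponential, it has three solutions whose first components are $\zeta^{-1/6}\mathrm{Ai}(e^{2\pi\I k/3}\zeta^{-2/3}x)$. Each is recessive along one stub. They are pairwise independent, and satisfy a linear relation with constant coefficients. The model also has three such sections: along a stub of type $ij$, take $\exp(-\zeta^{-1}\int_b\lambda_i)$ times a flat section of $\cL_0$ on sheet $i$. After rescaling by constants, we can define $\iota_p$ by matching the two triples. The expansion of $\mathrm{Ai}(y)$ is valid for $|\arg y|<\pi$. Since $|\arg\zeta-\vt|<\pi/2$, this range contains both closed sectors adjacent to the stub. The claim follows.

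\medskip

\ti{Gluing.} On an overlap, the stub factors are exponentially close to $1$. So locally $\iota_q\iota_p^{-1}$ is exponentially close to a bounded flat endomorphism of $\pi_*\cL_{\lambda/\zeta}$. An off-diagonal entry of such an endomorphism is a multiple of $\exp(-\zeta^{-1}\int\lambda_{ij})$. Being bounded on an open set, it is exponentially small on compact subsets of that set. After shrinking the cover slightly, $\iota_q\iota_p^{-1}$ is therefore exponentially close to a constant diagonal matrix $t_{qp}(\zeta)$, which has an asymptotic expansion with invertible leading term.

Regard $t$ as a \v Cech cochain for the cover $\{\pi^{-1}(U_p)\}$ of $\Sigma$, with values in $\C^\times$. It is a cocycle up to exponentially small errors, and its limit $t(0)$ is a cocycle. Projecting $\log(t/t(0))$ linearly onto the additive cocycles, we make $t$ a cocycle by an exponentially small change. Its class is represented by a connection $\de+\beta(\zeta)$, where $\beta(\zeta)\in\cH$ has an asymptotic expansion. Thus there are flat sections $f_p$ of $\de+\beta$ on $\pi^{-1}(U_p)$, bounded above and below, with $f_qt_{qp}=f_p$.

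On a disc around a branch point $\beta=0$, so $f_p$ commutes with the stub factors. Hence $f_p\iota_p$ identifies $\nabla(\zeta)$ with the local model for $\cL_{\lambda/\zeta+\beta}$. On overlaps these identifications agree up to $1+O(e^{-cR})$, where $c>0$ is now fixed.

\medskip

\ti{Conclusion.} Take any sequence $\zeta\to0$ in the narrow sector. Then $(\vt,\zeta,\beta(\zeta))$ is admissible. In a fine triangulation each edge lies in some $U_p$. Identify the fibers at the vertices by the maps $f_p\iota_p$. The edge transports of $\nabla(\zeta)$ then differ from $F^0_e$, and so from $F_e$, by an amount $\lesssim e^{-c'R}$, with $c'>0$ independent of the triangulation. By \S\ref{ssec:criterion},
\[
\nabla(\zeta)\simeq\Psi_\vt(\cL_{\lambda/\zeta+\beta(\zeta)+u})
\]
with $u$ exponentially small. Since the sequence was arbitrary, $\nabla(\zeta)$ is in the image for all small $\zeta$ in the narrow sector, and $\cX_\gamma e^{Z_\gamma/\zeta}$ has the asymptotic expansion of $\pm\exp(-\oint_\gamma\beta(\zeta))$. Finitely many narrow sectors cover $|\arg\zeta-\vt|\le\pi/2-\eps$. The expansions agree on their overlaps, because $\Psi_\vt$ is injective.

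Finally let $\vt_0$ be arbitrary, and apply what we have proved at a nearby generic phase $\vt_*$, with $\eps/2$ in place of $\eps$. By \eqref{eq:K}, for each small $\zeta$ the connection $\nabla(\zeta)$ has a preimage under $\Psi_\vt$ for all generic $\vt$ near $\vt_0$, within $e^{-cR}$ of its preimage under $\Psi_{\vt_*}$. A limit point of these as $\vt\to\vt_0\pm0$ is a preimage under $\Psi^\pm_{\vt_0}$, and has the same asymptotic expansion. This proves (C).

\subsection{Line defects and wall-crossing}\label{ssec:defects}

For a closed loop $\wp$ and generic $\vt$, the coefficients in
\[
\Tr F(\wp)=\sum_\gamma\overline{\underline\Omega}(\wp,\gamma,\vt)\,\cX_\gamma
\]
are the framed BPS degeneracies of the corresponding line defect \cite{GMN}. Evaluating the estimates of \S\ref{ssec:convergence} at $\beta=0$ and one small $\zeta\in e^{\I\vt}\R_{>0}$ gives
\[
|\overline{\underline\Omega}(\wp,\gamma,\vt)|\le N_\wp\,e^{N|Z_\gamma|},
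\]
uniformly in $\vt$. This holds with or without punctures.

On a closed surface, \eqref{eq:coefficients} gives a similar bound for the wall-crossing transformation $\cK_{\vt\vt'}$ of a sector. Its nonzero coefficients satisfy $\|u_\gamma\|\le e^{|Z_\gamma|/\eta}$, and also the support property $|Z_\gamma|\ge\eta\|\gamma\|$. Kontsevich and Soibelman expect this kind of analyticity for the wall-crossing structure of a spectral curve \cite[\S3.9]{KS}. We have proved it for the transformations defined by spectral networks; we have not compared them with any categorical definition of Donaldson-Thomas invariants.

\end{document}
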